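\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newcommand{\LL}{\mathbb L}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\Disc}{\mathrm{Disc}_n}
\newcommand{\Fin}{\mathrm{Fin}_*}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{Controlled homotopy equivalences and factorization homology of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a smooth $n$-manifold $M$, let $E_M$ be the presheaf of spaces of embeddings of finite disjoint unions of $n$-discs in $M$. It determines the factorization homology of $M$ with arbitrary coefficients. We show that it does not determine the homeomorphism type of a closed manifold: for every $n\geq 9$ there are arbitrarily many pairwise nonhomeomorphic smooth homology $n$-spheres with equivalent presheaves. They come from odd torsion in $H_{n+1}(B\pi,\LL)$, realized by homotopy equivalences with arbitrarily fine control. The main step concerns two manifolds which admit cell-like maps onto the same, possibly infinite-dimensional, space with the disjoint discs property. We prove that they have equivalent configuration categories and the same locally constant factorization algebras.
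\end{abstract}

\maketitle

\section*{\S 1. Introduction}

Let $M$ be a smooth $n$-manifold without boundary. Let $\Disc$ be the $\infty$-category of manifolds diffeomorphic to finite disjoint unions of copies of $\R^n$, with spaces of smooth embeddings as mapping spaces. The \emph{Disc-presheaf} of $M$ is the presheaf $E_M=\Emb(-,M)$ on $\Disc$. It consists of all framed configuration spaces of $M$, together with the maps which forget points and split them. The factorization homology $\int_MA$ of a symmetric monoidal functor $A$ on $\Disc$ is the coend of $A$ with $E_M$ (cf.\ \cite{AF}). The limit $T_\infty\Emb(N,M)$ of the Goodwillie--Weiss tower is the space of maps $E_N\to E_M$ (cf.\ \cite{BW1}).

Longoni and Salvatore showed that configuration spaces can distinguish homotopy equivalent closed manifolds \cite{LS}. Knudsen and Kupers proved that $E_M$ detects certain exotic spheres, but does not detect exotic structures on simply connected $4$-manifolds \cite{KnK}. Krannich and Kupers introduced a structure space which measures the difference between $M$ and $E_M$ \cite{KK}. With Mezher they studied which exotic spheres are detected by a bounded number of discs \cite{KKM}. In all examples known to us of closed manifolds with equivalent Disc-presheaves, the manifolds are homeomorphic.

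This leaves the question whether $E_M$, or equivalently factorization homology as a functor of its coefficients, determines a closed manifold up to homeomorphism. We shall answer it in the negative.

\begin{theorem}
For all $n\geq 9$ and $m\geq1$ there are closed smooth integral homology $n$-spheres $M_0,\dots,M_m$, no two of them homeomorphic, such that
$$E_{M_0}\simeq E_{M_1}\simeq\dots\simeq E_{M_m}.$$
In particular, $\int_{M_i}A\simeq\int_{M_j}A$ naturally in $A$, and $T_\infty\Emb(M_i,M_j)$ contains an equivalence.
\end{theorem}

The presheaves here are neither truncated nor localized.

The starting point is the description of controlled structures by Hegenbarth and Repov\v s \cite{HR}. For a $UV^1$-map $M\to B$ to a finite-dimensional compact ANR they lift the map $b:H_{n+1}(B,M,\LL)\to\cS(M)$, on a subgroup, to a bijection
$$a:H^+_{n+1}(B,M,\LL)\to\cS_{\varepsilon,\delta}(M\to B).$$
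Here $\LL$ is the periodic simply connected surgery spectrum. Thus one can improve the control of a structure by lifting a homology class to a finer control space. Dranishnikov, Ferry and Weinberger discovered that odd torsion classes lift all the way to an infinite-dimensional cell-like image of $M$ \cite{DFW}. We shall show that configurations of points can be transported across such an image.

To state this we need some terminology. A \emph{cell-like pair}
$$c=(M\xrightarrow{f}X\xleftarrow{g}N)$$
consists of topological $n$-manifolds $M,N$ without boundary, $n\geq5$, and proper cell-like maps onto a locally compact metric space $X$ with the disjoint discs property. The latter means that any two maps $D^2\to X$ can be approximated by maps with disjoint images. We do not assume that $X$ is finite-dimensional or an ANR. Configuration categories and factorization algebras are recalled in \S 2.

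\begin{theorem}
For a cell-like pair $c$, the configuration categories $\con(M)$ and $\con(N)$ are equivalent over the category of finite sets. For every symmetric monoidal $\infty$-category $\cC$, the spaces of locally constant factorization algebras on $M$ and on $N$ with values in $\cC$ are equivalent. The equivalence commutes with restriction to preimages of open subsets of $X$, and it preserves factorization homology whenever this is defined.
\end{theorem}

To compare Disc-presheaves one must also match the tangent bundles. Let $V\subset M$ be a compact codimension $0$ submanifold. We say that $c$ is \emph{supported in $V$} if there is a compact set $C=f^{-1}f(C)\subset\Int V$ such that $f$ and $g$ are one-to-one over $X\setminus f(C)$, and every map of a finite $2$-complex to $M$ can be approximated by maps missing $C$.

\begin{theorem}
Let $V\subset\R^n\subset S^n$, $n\geq6$, be a compact smooth codimension $0$ submanifold with $S^n\setminus V$ contractible. Let $M$ be a smooth $n$-manifold containing $V$, and let $c$ be a cell-like pair supported in $V$. Then $N$ has a smooth structure for which $E_N\simeq E_M$.
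\end{theorem}

Theorems 2 and 3 are proved in \S 4 and \S 5. In \S 6 we construct cell-like pairs from the map $a$. That construction is a version of the one in \cite{DFW}, and we include it because we need the condition on supports. Theorem 1 is deduced in \S 7, where the manifolds are distinguished by a form of Weinberger's higher $\rho$-invariant (cf.\ \cite{Wei}, \cite{DFW}).

\section*{\S 2. Locally constant factorization algebras}

We use the language of \cite{Lur}. A \emph{disc} in a topological $n$-manifold $M$ is an open subset homeomorphic to $\R^n$. If $M$ is smooth and $n\geq5$, every disc is diffeomorphic to $\R^n$ \cite{Sta}. Let $\Fin$ be the category of pointed sets $\langle k\rangle=\{*,1,\dots,k\}$. A map is \emph{inert} if every $j\neq*$ has exactly one preimage, and \emph{active} if only $*$ goes to $*$.

The objects of the category $\cO_M$ are the finite sequences of discs in $M$. A morphism $(D_1,\dots,D_k)\to(D'_1,\dots,D'_l)$ is a map $v:\langle k\rangle\to\langle l\rangle$ such that, for each $j\neq*$, the discs $D_i$ with $v(i)=j$ are pairwise disjoint and contained in $D'_j$. Let $\cP_M\subset\cO_M$ consist of the sequences of pairwise disjoint discs and the active morphisms. In any category over $\Fin$, let $\cW$ denote the morphisms lying over bijections. We put
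$$\con(M)=\cP_M[\cW^{-1}].$$
This is the $\infty$-category of discs over $M$ \cite[Prop.~2.19]{AF}, a model for the configuration category of \cite{BW2}.

Let $\cC^\otimes\to\Fin$ be a symmetric monoidal $\infty$-category. A \emph{locally constant factorization algebra} on $M$ is a functor $A:\cO_M\to\cC^\otimes$ over $\Fin$ which takes every morphism lying over an inert map to a cocartesian morphism. Let $\cA(M)$ be the space of these. The functor
$$\cP_M\to\cC,\qquad (D_1,\dots,D_k)\mapsto A(D_1)\otimes\dots\otimes A(D_k),$$
inverts $\cW$, and its colimit is the factorization homology of $A$.

We need three known facts.

\begin{enumerate}
\item[(I)] Let $q\mapsto U_q$ be a monotone map from a preordered set $Q$ to the open subsets of a space $Z$. If $\{q:z\in U_q\}$ is nonempty and downward directed for every $z\in Z$, then $\hocolim_Q U_q\to Z$ is a weak equivalence \cite[Theorem A.3.1]{Lur}.

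\item[(II)] Given a category with a subcategory $\cW$ containing the isomorphisms, consider for each $r\geq0$ the category of chains of $r$ composable morphisms and natural transformations with components in $\cW$. A functor which induces weak equivalences on all these categories induces an equivalence of the localizations at $\cW$ \cite[Theorem 3.8]{MG}.

\item[(III)] The presheaf $U\mapsto\cA(U)$ is the presheaf of sections of a fibration over $M$. Indeed, $\cA(U)$ is the space of algebras over the operad $\mathbb E_U$ \cite[Theorem 5.4.5.9]{Lur}, which is assembled from a family of little discs operads indexed by $U$ (cf.\ \cite[\S 5.4.5]{Lur}, \cite{Mat}). Hence $\cA$ takes a union of two open sets to a homotopy pullback, and takes an inclusion which is a homotopy equivalence to an equivalence.
\end{enumerate}

A smooth manifold has a \emph{tautological algebra} $\tau_M$ with values in $(\Disc,\sqcup)$, given by $\tau_M(D)=D$. Applying (I) to framed configuration spaces gives
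\begin{equation}\label{eq:colim}
E_M\simeq\hocolim_{(D_1,\dots,D_k)\in\cP_M}E_{D_1\sqcup\dots\sqcup D_k}.
\end{equation}

\section*{\S 3. Configuration spaces of cell-like images}

Let $f:M\to X$ be a proper cell-like map from a manifold onto a metric space. Then $f$ is a weak equivalence over every open subset of $X$, maps of finite polyhedra to $X$ lift approximately to $M$, and $X$ is locally $j$-connected for all $j$ (cf.\ \cite{Lac}, \cite[\S 16]{Dav}). None of this requires $\dim X<\infty$. The same applies to the powers $f^k$.

Write $F_k(Z)\subset Z^k$ for the space of $k$-tuples of distinct points. For $U\subset X$ open, put $F_k^f(U)=(f^k)^{-1}F_k(U)$.

\begin{lemma}
Suppose that $n\geq5$ and that $X$ has the disjoint discs property.
\begin{enumerate}
\item[(a)] Every point inverse $f^{-1}(x)$ has a neighborhood basis of discs.
\item[(b)] For $U\subset X$ open, the maps $F_k(f^{-1}U)\leftarrow F_k^f(U)\to F_k(U)$ are weak equivalences.
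\end{enumerate}
\end{lemma}

\begin{proof}
(a) Of two disjoint approximations to a map $D^2\to X$, one misses $x$. Since $X$ is locally $1$-connected, a loop in $U\setminus\{x\}$ which contracts in an open set $U$ therefore contracts in $U\setminus\{x\}$. The same then holds for $f^{-1}U\setminus f^{-1}(x)\subset f^{-1}U$. Thus the cell-like set $f^{-1}(x)$ satisfies McMillan's cellularity criterion and is cellular (cf.\ \cite[\S 18]{Dav}).

(b) We may take $U=X$. The right-hand map is a restriction of $f^k$ over an open set, hence a weak equivalence.

By the disjoint discs property, applied to each pair of coordinates in turn, arcs and $2$-discs in $X^k$ can be approximated by arcs and discs in $F_k(X)$. By local $1$-connectedness, $F_k(X)\subset X^k$ is an equivalence on fundamental groupoids. Hence so is $F^f_k(X)\subset M^k$. The same is true of $F_k(M)\subset M^k$ by general position. It remains to prove that
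$$H_*(F_k(M),F_k^f(X);\Lambda)=0$$
for every local system $\Lambda$ on $M^k$.

Let $\Delta\subset\Delta'$ be the complements of $F_k(M)$ and $F_k^f(X)$ in $M^k$. By Poincar\'e duality the group in question is $H_c^{nk-*}(\Delta'\setminus\Delta;\Lambda')$. Here $\Lambda'$ is $\Lambda$ twisted by the orientation system, and we use sheaf cohomology. So we must show that $H_c^*(\Delta';\Lambda')\to H_c^*(\Delta;\Lambda')$ is an isomorphism.

Now $\Delta$ and $\Delta'$ are the unions of the closed sets $\{m_i=m_j\}$ and $\{f(m_i)=f(m_j)\}$. Their intersections $\Delta_P\subset\Delta'_P$ are indexed by partitions $P$ of $\{1,\dots,k\}$. If $P$ has $s$ blocks, both $\Delta_P$ and $\Delta'_P$ map properly onto $X^s$, and the fibres are products of point inverses of $f$. On such a fibre $\Lambda'$ is constant and the cohomology is that of a point. By proper base change, $H_c^*(\Delta'_P;\Lambda')\cong H_c^*(\Delta_P;\Lambda')$. The Mayer--Vietoris spectral sequence finishes the proof.
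\end{proof}

\section*{\S 4. Proof of Theorem 2}

We shall put the discs of $M$ and of $N$ into a single category. To a disc $D\subset M$ associate the triple of open sets
$$D_M=D,\qquad D_X=X\setminus f(M\setminus D),\qquad D_N=g^{-1}(D_X).$$
To a disc in $N$ associate a triple in the symmetric way. In both cases
$$D_X=\{x:f^{-1}(x)\subset D_M\}=\{x:g^{-1}(x)\subset D_N\}.$$
Write $D\leq D'$ if the triple of $D$ is termwise contained in that of $D'$. For a disc $D\subset M$ this just means $D\subset D'_M$, and similarly in $N$. Disjoint discs in the same manifold have termwise disjoint triples.

Define a category $\cO_c$ over $\Fin$. Its objects are those of $\cO_M$ and those of $\cO_N$, with the two empty sequences identified. Mixed sequences are not allowed. Morphisms are defined as in \S 2, with $\leq$ in place of inclusion. The subcategory $\cP_c$ and the space $\cA(c)$ are also defined as in \S 2. Then $\cO_M$ and $\cO_N$ are full subcategories of $\cO_c$.

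A \emph{target} $T=(T_1,\dots,T_l)$ is either an object of $\cO_c$ or the one-term sequence $\mathbf 1$ consisting of the triple $(M,X,N)$. We regard $\mathbf 1$ as lying both in $M$ and in $N$. For $v:\langle k\rangle\to\langle l\rangle$, let $Q(v,T)$ be the set of objects $D$ for which $v$ satisfies the conditions for a morphism $D\to T$. It is preordered termwise by $\leq$. Let $Q_M(v,T)$ be the subset of objects lying in $M$.

\begin{lemma}
\begin{enumerate}
\item[(a)] If $T$ lies in $M$, then $Q_M(v,T)\subset Q(v,T)$ is a weak equivalence.
\item[(b)] If $T\leq T'$ are objects of $\cO_c$, then $Q(v,T)\subset Q(v,T')$ is a weak equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
For any of our triples $U$, let $\Phi_k(U)$ be the diagram
$$F_k(U_M)\leftarrow F_k^f(U_X)\to F_k(U_X)\leftarrow F_k^g(U_X)\to F_k(U_N).$$
Let $k_j$ be the number of $i\in\{1,\dots,k\}$ with $v(i)=j$, and form the termwise product
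$$\Phi(v,T)=\Phi_1(M,X,N)^{k_*}\times\prod_{j=1}^l\Phi_{k_j}(T_j).$$
If $T$ lies in $M$, then $(T_j)_N=g^{-1}(T_j)_X$, so the last three arrows are weak equivalences by Lemma 1(b). Hence
\begin{equation}\label{eq:first}
M^{k_*}\times\prod_jF_{k_j}((T_j)_M)\longrightarrow\hocolim\Phi(v,T)
\end{equation}
is a weak equivalence. The symmetric statement holds in $N$. In particular, $\hocolim\Phi(\mathrm{id},D)$ is weakly contractible for every object $D$.

For $D\in Q(v,T)$, each term of $\Phi(\mathrm{id},D)$ is an open subset of the corresponding term of $\Phi(v,T)$. We check the hypothesis of (I) for all five terms.

A point $(m_i)$ of the first term belongs to the subset given by $D$ exactly when $m_i\in(D_i)_M$ for all $i$. Sufficiently small discs in $M$ around the $m_i$ form an element of $Q(v,T)$ below any finite set of such $D$. The last term is symmetric.

A point of one of the three middle terms has an image $(x_i)\in X^k$, with $x_i\neq x_{i'}$ whenever $i\neq i'$ and $v(i)=v(i')\neq*$. It belongs to the subset given by $D$ exactly when $x_i\in(D_i)_X$ for all $i$. This time the required lower bounds are given by small discs around the sets $f^{-1}(x_i)$, which exist by Lemma 1(a).

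Commuting the homotopy colimits, we obtain weak equivalences
$$|Q(v,T)|\leftarrow\hocolim_{D\in Q(v,T)}\ \hocolim\Phi(\mathrm{id},D)\to\hocolim\Phi(v,T),$$
natural in $T$. Using only discs in $M$ and only first terms identifies $|Q_M(v,T)|$, compatibly, with the source of \eqref{eq:first}. This proves (a).

It also proves (b) when $T$ and $T'$ lie in the same manifold, since an inclusion of discs induces equivalences of configuration spaces. By symmetry it remains to treat $T$ in $M$ and $T'$ in $N$. Pick $m_j\in T_j$ and put $x_j=f(m_j)\in(T'_j)_X$. By Lemma 1(a) we can choose, from right to left, objects
$$G^1\leq G^2\leq G^3\leq T'$$
lying in $M$, $N$, $M$ respectively, with $x_j\in(G^i_j)_X$. The functor $Q(v,-)$ takes $G^1\leq G^3$ and $G^2\leq T'$ to weak equivalences. By two-out-of-six it does so for $G^1\leq T'$. Finally, small discs around the $m_j$ give an object $G^0$ in $M$ below both $G^1$ and $T$. Then $G^0\leq T$ and $G^0\leq T'$ give weak equivalences, and hence so does $T\leq T'$.
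\end{proof}

For composable maps $v_1,\dots,v_r$ in $\Fin$, let $Q(v_1,\dots,v_r;T)$ be the termwise preordered set of chains $D^1\to\dots\to D^r\to T$ lying over them. Lemma 2 extends to these sets by induction on $r$. Indeed, Thomason's theorem gives
$$|Q(v_1,\dots,v_r;T)|\simeq\hocolim_{D\in Q(v_r,T)}|Q(v_1,\dots,v_{r-1};D)|,$$
and likewise for $Q_M$. By the inductive form of (b), the diagram on the right consists of weak equivalences. The homotopy colimit of such a diagram is unchanged by restriction along a weak equivalence of indexing categories. Thus (b) for $r$ follows from Lemma 2(b), and (a) for $r$ follows from Lemma 2(a) and the inductive form of (a).

The categories of chains in (II) are fibred over groupoids of chains in $\Fin$. For $\cO_c$ the fibres are the sets just considered, with $T$ the empty sequence. For $\cP_c$ they are those with $T=\mathbf 1$ and all $v_i$ active. Therefore the inclusions induce equivalences
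\begin{equation}\label{eq:loc}
\begin{gathered}
\cO_M[\cW^{-1}]\simeq\cO_c[\cW^{-1}]\simeq\cO_N[\cW^{-1}],\\
\con(M)\simeq\cP_c[\cW^{-1}]\simeq\con(N).
\end{gathered}
\end{equation}

So every $A\in\cA(M)$ has an essentially unique extension to a functor $\cO_c\to\cC^\otimes$ over $\Fin$ which inverts $\cW$. We claim that it lies in $\cA(c)$. Let $v$ be inert. In the preordered set of morphisms of $\cO_c$ over $v$, the property of having cocartesian image is constant on components, because $\cW$ is inverted. By (a) for chains, every component contains a morphism of $\cO_M$. This proves the claim. Thus the restrictions
\begin{equation}\label{eq:alg}
\cA(M)\leftarrow\cA(c)\to\cA(N)
\end{equation}
are equivalences. They commute with restriction to the cell-like pair $c|U$ over an open set $U\subset X$.

An element of $\cA(c)$ gives a functor $\cP_c\to\cC$ which inverts $\cW$. Localization functors are cofinal, so by \eqref{eq:loc} its restrictions to $\cP_M$ and $\cP_N$ have the same colimit. This proves Theorem 2. \qed

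\section*{\S 5. Proof of Theorem 3}

Take $\cC=\Disc$. If both manifolds of a cell-like pair $c$ are smooth, let $\cT(c)$ be the homotopy fibre of
$$\cA(c)\to\cA(M)\times\cA(N)$$
over $(\tau_M,\tau_N)$. By \eqref{eq:colim} and \eqref{eq:loc}, a point of $\cT(c)$ gives an equivalence $E_M\simeq E_N$. This space has the following properties.

\begin{enumerate}
\item[(T1)] The presheaf $U\mapsto\cT(c|U)$ takes a union of two open sets to a homotopy pullback, and takes an inclusion which is a weak equivalence to an equivalence. This follows from (III) and \eqref{eq:alg}.

\item[(T2)] If $f$ and $g$ are homeomorphisms and $f^{-1}g$ is a diffeomorphism, then $\cT(c)$ has a \emph{canonical point}, compatible with restriction. It is the pullback of $\tau_M$ along the evident retraction $\cO_c\to\cO_M$.

\item[(T3)] Suppose that composing $f$ and $g$ with a map $X\to X'$ gives another cell-like pair $c'$. Then $D\leq D'$ for $c'$ implies $D\leq D'$ for $c$. The resulting functor $\cO_{c'}\to\cO_c$ is the identity on $\cO_M$ and $\cO_N$. By \eqref{eq:alg} it induces an equivalence $\cT(c)\simeq\cT(c')$, natural for open subsets of $X'$.
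\end{enumerate}

We also note that the conditions defining support imply the disjoint discs property. One lifts two discs approximately to $M$, pushes them off $C$, and separates them by general position.

Now let $c$ be as in Theorem 3. We first transplant it to $\R^n$. Let $V_-$ be $V$ with a thin collar removed, so that $C\subset\Int V_-$, and put $H=\R^n\setminus V_-$. Glue $H$ to the three spaces of $c|f(\Int V)$ along the collar $\Int V\setminus V_-$. This gives a cell-like pair
$$c_0=(\R^n\to X_0\leftarrow N_0)$$
supported in $V$. We regard $H$ as an open subset of all three spaces. Let $D$ be a large closed round ball and $H_\infty=\R^n\setminus D\subset H$. Since $H\cup\{\infty\}$ is a contractible manifold, $H$ is simply connected, and by excision $H_\infty\subset H$ is a homotopy equivalence.

\smallskip\noindent\emph{The smooth structure.} The compact manifold $N_0\setminus H_\infty$ is contractible and has boundary $S^{n-1}$. By the topological Poincar\'e conjecture and the Alexander trick, there is a homeomorphism $\varphi:N_0\to\R^n$ which is the identity on $H_\infty$.

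The standard smooth structure on $H$ and the one pulled back by $\varphi$ agree near infinity. The exterior of a large ball is a deformation retract of $H$, so the two structures are concordant relative to such an exterior \cite[Essay IV]{KS}. Hence they are isotopic relative to it, by an isotopy which is arbitrarily small in the majorant sense \cite[Essay I, Theorem 4.1]{KS}. Such an isotopy extends by the identity to $N_0$. After enlarging $D$, we may therefore assume that $\varphi|H$ is a smooth embedding.

Give $N_0$ the smooth structure for which $\varphi$ is a diffeomorphism. It is standard on $H$. Its restriction to $g^{-1}f(\Int V)$ thus fits together with the structure of $M\setminus V_-$ to give a smooth structure on $N$.

\smallskip\noindent\emph{A point of $\cT(c)$.} Consider the pair $c_1=(\R^n\xrightarrow{\mathrm{id}}\R^n\xleftarrow{\varphi}N_0)$. Collapse the complement of $H_\infty$ in the middle space to a point. This turns both $c_0$ and $c_1$ into the same cell-like pair
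$$\R^n\to\R^n/D\leftarrow N_0,$$
and changes nothing over $H_\infty$. By (T3), the canonical point of $\cT(c_1)$ gives a point $t\in\cT(c_0)$ whose restriction to $H_\infty$ lies in the canonical component.

By (T1), $\cT(c_0|H)\to\cT(c_0|H_\infty)$ is an equivalence. So $t|H$ also lies in the canonical component. Therefore the restriction of $t$ to $f(\Int V)$ is a point of $\cT(c|f(\Int V))$ which is canonical on the collar, up to a path. By (T1) it can be glued to the canonical point over $f(M\setminus V_-)$. Hence $\cT(c)\neq\emptyset$. \qed

\section*{\S 6. The map $a$ and cell-like pairs}

We write $\operatorname{asm}$ for the assembly map from $\LL$-homology to the Wall groups.

\begin{proposition}
Let $M$ be a closed connected oriented smooth $n$-manifold, $n\geq7$, and $V\subset M$ a compact connected smooth codimension $0$ submanifold. Let $V\to Y$ be a $3$-connected map to a finite polyhedron, and let $\alpha\in H_{n+1}(Y,\LL)$ have odd order.

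Then there are a cell-like pair $M\to X\leftarrow N$ supported in $V$, and a normal cobordism from $\mathrm{id}_M$ to a homotopy equivalence $N\to M$, whose surgery obstruction is the image of $\operatorname{asm}(\alpha)$ under $\pi_1Y\cong\pi_1V\to\pi_1M$.
\end{proposition}

We first recall what we need about $a$ (cf.\ \cite[Theorems 2 and 3]{HR}, \cite{PQR}). Let $p:M\to B$ be a $UV^1$-map onto a finite-dimensional compact metric ANR. Let $\varepsilon$ be small, and let $\delta\leq\varepsilon$ be small in terms of $\varepsilon$. For $\gamma\in H_{n+1}(B,\LL)$, write $a(\gamma)$ for the value of $a$ on the image of $\gamma$ in $H^+_{n+1}(B,M,\LL)$.

The class $a(\gamma)$ is given by controlled Wall realization. It is represented by the $\delta$-equivalence at the end of a normal cobordism from $\mathrm{id}_M$ with controlled surgery obstruction $\gamma$. The ordinary obstruction of this cobordism is $\operatorname{asm}(\gamma)$. Any two representatives differ, up to $\varepsilon$-homotopy over $B$, by a homeomorphism of their domains.

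Controlled obstructions are natural in the control space, and they are unchanged by sufficiently small changes of the control map. Hence there is $\eta>0$ with the following property.
\begin{enumerate}
\item[(N)] If $p':M\to B'$ is another such map and $r:B'\to B$ satisfies $d(rp',p)<\eta$, then a sufficiently finely controlled representative of $a(\gamma')$ also represents $a(r_*\gamma')$.
\end{enumerate}

We also use the controlled Bestvina--Walsh theorem \cite{BFM}. Suppose that a map from a compact connected manifold of dimension $\geq7$ to a connected finite polyhedron has the relative lifting property for $3$-dimensional polyhedra, up to $\mu$-homotopy. Then it is homotopic to a $UV^2$-map by a homotopy of size at most a universal constant times $\mu$. In particular, a $3$-connected map is homotopic to a $UV^2$-map.

Fix an odd $q$ with $q\alpha=0$, and let $h_*$ be $\LL$-homology with $\Z/q$ coefficients. This is $KO$-homology mod $q$. By \cite{AH}, $\widetilde h_*(K(G,3))=0$ for every finitely generated free abelian group $G$. The next lemma is the Edwards--Walsh construction \cite{Wal}, as used by Dranishnikov \cite{Dra}.

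\begin{lemma}
Let $K$ be a connected finite simplicial complex of mesh $<\mu$, and $\beta\in h_*(K)$. There are a connected finite polyhedron $K'$ and a map $\omega:K'\to K$ such that $\beta\in\operatorname{im}\omega_*$, and such that the restriction of $\omega$ to any $4$-dimensional subpolyhedron is $\mu$-close to a map into $K^{(3)}$.
\end{lemma}

\begin{proof}
For $\dim\sigma\leq3$ put $Z_\sigma=\sigma$. For larger $\sigma$, obtain $Z_\sigma$ from $\bigcup_{\tau<\sigma}Z_\tau$ by attaching cells of dimension $\geq5$ to kill $\pi_j$ for $j\geq4$. Then $Z_\sigma=K(\pi_3\sigma^{(3)},3)$. The union $Z$ of these spaces has a map to $K$ taking $Z_\sigma$ to $\sigma$. It is an $h_*$-isomorphism by Mayer--Vietoris.

Cellular approximation pushes a map from a $4$-dimensional polyhedron to $Z$ into $K^{(3)}$, keeping points of $Z_\sigma$ in $Z_\sigma$. Choose a finite subcomplex of $Z$ which contains $K^{(3)}$ and carries a lift of $\beta$. Let $K'$ be a connected polyhedral neighborhood of it in Euclidean space which retracts onto it.
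\end{proof}

A \emph{stage} consists of a compact connected codimension $0$ PL submanifold $R\subset\Int V$, a $UV^2$-map $u:R\to K$ onto a finite polyhedron, and a class $\beta\in h_{n+2}(K)$. The adjunction space $B=M\cup_uK$ is a finite-dimensional compact ANR, and the quotient map $p:M\to B$ is $UV^2$. We write $O_s(y)$ for the open ball of radius $s$ about $y$.

\begin{lemma}
Let a stage, a metric on $B$, a number $\eta>0$ and a compact $2$-dimensional subpolyhedron $P\subset M$ be given. There are a stage $(R',u',K',\beta')$ with $R'\subset\Int R\setminus P$, and a map $r:B'\to B$, such that:
\begin{enumerate}
\item[(a)] $rp'=p$ off $R$, $rp'(R)\subset K$, $r_*\beta'=\beta$, and $d(rp',p)<\eta$;
\item[(b)] every point inverse $p'^{-1}(y)$ contracts in $p^{-1}O_\eta(r(y))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\mu$ very small and subdivide $K$ to mesh $<\mu$. As $u$ is $UV^2$, there is a map $\ell:K^{(3)}\to\Int R$ with $u\ell$ $\mu$-close to the inclusion. Let $\omega:K'\to K$ and a lift $\beta'$ of $\beta$ be given by Lemma 3. Triangulate $K'$ finely.

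Composing the map from Lemma 3 with $\ell$ gives $e:K'^{(4)}\to\Int R$ with $d(ue,\omega)<3\mu$. By general position we may assume that $e$ embeds $K'^{(3)}$ piecewise linearly in $\Int R\setminus P$. Let $R'$ be a regular neighborhood of the image, so thin that the tracks of the collapse $\rho:R'\to K'^{(3)}$ have $u$-diameter $<\mu$.

The composite $R'\to K'^{(3)}\subset K'$ has the lifting property for $3$-dimensional polyhedra, up to an error which tends to zero with the mesh of $K'$. So it is close to a $UV^2$-map $u'$. For $y\in K'$, the set $\rho(u'^{-1}(y))$ then lies in a small subcomplex of $K'^{(3)}$ near $y$. If the mesh is fine enough, local contractibility and cellular approximation contract this subcomplex inside $K'^{(4)}\cap\omega^{-1}O_\mu(\omega(y))$. Applying $e$, we see that $u'^{-1}(y)$ contracts in $u^{-1}O_{5\mu}(\omega(y))$.

In particular, $\omega u'$ is $5\mu$-close to $u|R'$. For small $\mu$, homotopy extension gives a map $\bar u:R\to K$ which is $\eta$-close to $u$, equals $\omega u'$ on $R'$, and equals $u$ on $\partial R$. Define $r$ by $\omega$ on $K'$, by $\bar u$ on $R$, and by $p$ elsewhere. Then (a) and (b) hold.
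\end{proof}

\begin{proof}[Proof of the Proposition]
For the first stage, let $R_1$ be $V$ minus a collar, and let $u_1:R_1\to K_1=Y$ be a $UV^2$-map in the given homotopy class. Let $\beta_1$ have Bockstein $\alpha$. At stage $i$, let $\alpha_i\in H_{n+1}(B_i,\LL)$ be the image of the Bockstein of $\beta_i$. Choose a countable family of PL maps of finite $2$-complexes to $M$ which is dense for each complex, and let $P_1,P_2,\dots$ be their images.

Suppose we have stage $i$, a metric on $B_i$, constants $\delta_i\leq\varepsilon_i<1$, and a representative $\phi_i:N_i\to M$ of $a(\alpha_i)$. Apply Lemma 4 with $P=P_i$ and with $\eta<1$ as in (N). This gives stage $i+1$ and $r_i:B_{i+1}\to B_i$, with $d(r_ip_{i+1},p_i)<1$. By Lemma 4(b) and compactness, we can choose the metric on $B_{i+1}$ so large that:
\begin{enumerate}
\item[(A)] $r_i$ shrinks distances by a factor of at least $100$;
\item[(B)] $p_{i+1}^{-1}O_{20}(y)$ contracts in $p_i^{-1}O_2(r_i(y))$ for every $y$.
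\end{enumerate}
Now choose $\varepsilon_{i+1}$ and $\phi_{i+1}$ so that (N) applies. Then $\phi_{i+1}$ and $\phi_i$ represent the same controlled structure over $B_i$. Using the resulting homeomorphisms, we identify all $N_i$ with $N=N_1$ in such a way that:
\begin{enumerate}
\item[(C)] $\phi_{i+1}$ is a $1$-equivalence over $B_i$, and $d(p_i\phi_{i+1},p_i\phi_i)<1$.
\end{enumerate}
The first stage supplies the required normal cobordism.

Let $X=\varprojlim(B_i,r_i)$ and $g_i=p_i\phi_i$. Then $d(r_ig_{i+1},g_i)<2$. By (A), the maps $r_i\cdots r_{j-1}g_j$ converge as $j\to\infty$ to a map within distance $3$ of $g_i$. These limits define $g:N\to X$. For $x=(x_i)\in X$ put
$$S_i=\{z\in N: d(g_i(z),x_i)\leq10\}.$$
These compact sets are nonempty by (C), and by (A) their intersection is $g^{-1}(x)$.

By (B), $\phi_{i+1}|S_{i+1}$ is null-homotopic in $p_i^{-1}O_2(x_i)$. Apply a controlled inverse of $\phi_{i+1}$ and use (C). It follows that $S_{i+1}$ is contained in, and contracts in, $g_i^{-1}O_4(x_i)\subset S_i$. So $g$ is cell-like. The same argument with $\mathrm{id}_M$ in place of $\phi_i$ gives a cell-like map $f:M\to X$.

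By Lemma 4(a), the $i$-th coordinate of $f$ equals $p_i$ off $R_i$ and maps $R_i$ into $K_i$. Hence $C=\bigcap R_i$ satisfies $C=f^{-1}f(C)$, and $f$ is one-to-one off $C$. Also, $C$ misses every $P_i$. As noted in \S 5, this gives the disjoint discs property.Finally, over the manifold $X\setminus f(C)$ the map $g$ is a proper cell-like map of manifolds. By Siebenmann's theorem \cite{Sie} we can replace it there by a homeomorphism, with an error tending to zero near $f(C)$. The resulting pair is supported in $V$.
\end{proof}

\section*{\S 7. Proof of Theorem 1}

Let $n\geq9$ and $q=3^m$, and let $S=S^{n+5}\cup_qe^{n+6}$ be the Moore space. By Leary's theorem \cite{Lea} there are a finite connected locally CAT(0) cubical complex $Y$ and a homology isomorphism $t:Y\to S$. Put $\pi=\pi_1Y$, so that $Y=B\pi$. By \cite{BL}, the assembly map
$$H_{n+1}(Y,\LL)[\tfrac12]\to L_{n+1}(\Z\pi)[\tfrac12]$$
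is an isomorphism. The map $t$ identifies the torsion subgroup of its source with
$$\widetilde H_{n+1}(S,\LL)=L_{-4}(\Z)/q=\Z/q.$$
For $0\leq i\leq m$ choose $\alpha_i\in H_{n+1}(Y,\LL)$ of order $3^i$.

\smallskip\noindent\emph{The manifolds.} The free abelian group $H_3(Y^{(3)})$ is generated by attaching maps of $4$-cells, since $H_3(Y)=0$. Attach $4$-cells to $Y^{(3)}$ along a basis. This gives a finite acyclic $4$-complex $J$ with a $3$-connected map $J\to Y$.

Embed a polyhedral model of $J$ in $\R^n$, and let $V$ be a smooth regular neighborhood. Then $S^n\setminus V$ is simply connected by general position and acyclic by Alexander duality, hence contractible. Put $W=V\times[0,1]$ and $M=\partial W$. This is a homology sphere with fundamental group $\pi$, and it contains $V$.

Apply the Proposition to $\alpha_i$ and call the resulting manifold $M_i$. It is homotopy equivalent to $M$, and by Theorem 3 it has a smooth structure with $E_{M_i}\simeq E_M$. Attaching the normal cobordism to $W$ gives a degree $1$ normal map $W_i\to W$. It restricts to a homotopy equivalence $M_i=\partial W_i\to M$, and its surgery obstruction is $\operatorname{asm}(\alpha_i)$.

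\smallskip\noindent\emph{They are not homeomorphic.} Suppose $\psi:M_i\to M_j$ is a homeomorphism. Form the closed orientable manifold $P=W_i\cup_\psi W_j$, of dimension $d=n+1$. It has a degree $1$ map to the Poincar\'e complex $Z$ obtained as the double mapping cylinder of
$$W\leftarrow M_i\cong M_j\to W.$$
Identify $\pi_1Z$ with $\pi$ by the first copy of $W$. The second copy then induces an automorphism $\theta$ of $\pi$.

We claim that the symmetric signature $\sigma^*(Z)\in L^d(\Z\pi)$ vanishes. Up to homotopy, $Z$ is obtained from $J$ by attaching cells of dimension $\geq d-4\geq6$. There are no $5$-cells, so its $\Z\pi$-chain complex splits as $C'\oplus C''$, with $C'$ in degrees $\leq4$ and $C''$ in degrees $\geq d-4$. The symmetric structure projects to zero on $C'$, since $C'\otimes C'$ vanishes in degrees $\geq d$. For degree reasons, Poincar\'e duality restricts to an equivalence $(C')^{d-*}\to C''$. Thus the projection to $C'$ is an algebraic null-cobordism, which proves the claim.

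The map $P\to Z$ is a homotopy equivalence on the separating hypersurface, so its kernel is the sum of the kernels of $W_i\to W$ and $W_j\to W$. Invert $2$, and identify quadratic with symmetric $L$-theory by symmetrization. We get (cf.\ \cite{Ran1})
$$\sigma^*(P)=\operatorname{asm}(\alpha_i\pm\theta_*\alpha_j).$$
On the other hand, $\sigma^*(P)=\operatorname{asm}(u_*[P]_{\LL})$, where $u:P\to Y$ is the reference map and $[P]_{\LL}$ is the $L$-theory fundamental class \cite[\S 16]{Ran2}. Hence
$$\alpha_i\pm\theta_*\alpha_j=u_*[P]_{\LL}\in H_{n+1}(Y,\LL)[\tfrac12].$$
The map $tu$ is null-homotopic, because $P$ has dimension $n+1$ and $S$ is $(n+4)$-connected. So the torsion element on the left has zero image in $\widetilde H_{n+1}(S,\LL)$, and it vanishes. Thus $\alpha_i$ and $\alpha_j$ have the same order, i.e.\ $i=j$. \qed

\medskip\noindent\emph{Remarks.}
\begin{enumerate}
\item[(I)] There are parallelizable examples. The proof is unchanged if one attaches an orientable $1$-handle to $W$ and uses $Y\vee S^1$ in the signature argument. This replaces $M$ by $M\#(S^1\times S^{n-1})$, which is parallelizable by \cite{BK}.

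Let $\mathrm{Fr}$ be the presheaf of framings on $\Disc$. A framing of $M$ is a map $E_M\to\mathrm{Fr}$, and presheaves over $\mathrm{Fr}$ are presheaves on framed discs. So these nonhomeomorphic manifolds have framings for which every $\mathbb E_n$-algebra has the same factorization homology on all of them.

\item[(II)] For configuration categories there are simply connected examples. In \cite[\S 2]{DFW} one finds closed $2$-connected $7$-manifolds $M,N$ with a common cell-like image, such that the topological tangent bundle is stably trivial for $M$ but not for $N$. Multiplying by $S^5$ gives the disjoint discs property, by general position in that factor. By Theorem 2, the nonhomeomorphic manifolds $M\times S^5$ and $N\times S^5$ have equivalent configuration categories.

\item[(III)] We do not know whether Theorem 1 holds for $5\leq n\leq8$.
\end{enumerate}

\end{document}
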